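\documentclass[a4paper,cleveref,british]{lipics-v2021}
\usepackage{amsmath,amssymb,mathtools}
\nolinenumbers
\hideLIPIcs

\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\Wone}{\ensuremath{\mathsf{W}[1]}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\spl}{\operatorname{sp}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\tw}{\operatorname{tw}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Finding patterns of linear treewidth is W[1]-hard}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}

\begin{document}
\maketitle

\begin{abstract}
We show that deciding whether a pattern $H$ is a subgraph of a host $G$ is \Wone-hard, parameterised by $|H|$, for every recursively enumerable class of patterns that is not \emph{fragmentable}. A class is fragmentable if its members can be broken into pieces of bounded size by deleting an arbitrarily small fraction of their vertices. In particular, this proves Grohe's embedding conjecture for all classes of linear treewidth, among them every class of dense graphs and every class of expanders. Lin's theorem on balanced bicliques is a special case.

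The reductions are deterministic and need no symmetry, rigidity or closure property of the patterns. They produce hosts that either contain $H$ as an induced subgraph or do not contain it at all, so they also apply to patterns with prescribed non-edges. For patterns of maximum degree $\Delta$, hardness persists in $\Delta$-degenerate hosts.
\end{abstract}

\section{Introduction}

Which patterns can be found quickly in a large graph? Drange, Greaves, Muzi, and Reidl~\cite{DGMR} took up this question for bicliques, co-matchings, ladders and shattered sets, and obtained fast algorithms by assuming that the host graph is degenerate. We study the limits of such results. For which patterns is an assumption on the host needed, and for which does even degeneracy not help?

The central conjecture on the first question is due to Grohe~\cite{Grohe}. Subgraphs of bounded treewidth can be found in fixed-parameter time~\cite{PV,AYZ}, and the \emph{embedding conjecture} asserts that every other class of patterns is \Wone-hard. The obstacle to a hardness proof is that the host carries no colours. A reduction intends each host vertex to play one particular pattern vertex, but a copy of the pattern need not respect this. A bipartite pattern, for instance, fits entirely into any sufficiently dense corner of the host. Bicliques~\cite{Lin} and grids~\cite{CGL} each resisted for years, and their proofs use the exact shape of the pattern.

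Our main result, \Cref{thm:main}, proves the conjecture under a condition that does not refer to the shape: \emph{every class of patterns that is not fragmentable is \Wone-hard}. So, unless $\mathsf{FPT}=\Wone$, the patterns of a tractable class fall apart into small pieces once a small fraction of their vertices is removed, and in particular they have treewidth $o(|H|)$. On the second question, we show that non-fragmentable patterns of bounded degree remain hard in hosts of bounded degeneracy. We do not classify the fragmentable classes, which include all planar ones.

The idea is to put unintended copies to use. We describe $H$ as a structured part plus an exceptional set, which we choose as small as possible. The host has many copies of the structured part, but only one copy of each exceptional vertex. Any embedding of $H$ into this host gives a new description of $H$ with no more exceptional vertices, and we compare it with the optimum. We apply this twice in \Cref{sec:general}. The first application removes the dense part of $H$ by lowering a degree bound step by step. Either some step is expensive, and then $H$ encodes the clique problem, or the total cost is small. The second application treats the sparse remainder. There, either an optimal description encodes a hard homomorphism problem, or it can be improved by a fixed amount, which cannot happen indefinitely. \Cref{sec:applications} lists consequences.

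\medskip
\noindent\textbf{\textsf{Prior work.}}
Grohe's theorem on homomorphisms~\cite{Grohe} implies the embedding conjecture for classes whose cores have unbounded treewidth. It gives nothing for bipartite patterns. Lin~\cite{Lin} proved that bicliques are hard. Our first reduction borrows his ideas of labelling host vertices by edges of the clique instance and of counting their endpoints with a threshold graph. We need a threshold graph \emph{all} of whose small subgraphs are sparse, and we obtain it from generic polynomials, in the spirit of Bukh~\cite{Bukh} and of Bukh, Karthik C.\,S., and Narayanan~\cite{BKN}. Chen, Grohe, and Lin~\cite{CGL} proved that grids and walls are hard, by a criterion that asks for a rigid skeleton in the pattern. The host in our second reduction is a variant of their product. We replace the search for a rigid skeleton by an extremal choice that is always available.

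Jansen and Marx~\cite{JM} studied hereditary pattern classes. Manurangsi, Rubinstein, and Schramm~\cite{MRS} obtained lower bounds for bicliques and other dense patterns from a strengthened planted clique hypothesis, which is an average-case assumption. Complete classifications are known for finding induced subgraphs~\cite{CTW}, for counting subgraphs~\cite{CM}, and for counting subgraphs of degenerate hosts~\cite{BR}. We know of no published \Wone-hardness result that covers all dense bipartite patterns or all bipartite expanders.

\section{Preliminaries}

Let $[k]=\{1,\dots,k\}$. Graphs are finite and simple. We write $|H|$, $\|H\|$, $\Delta(H)$ and $\tw(H)$ for the number of vertices, number of edges, maximum degree and treewidth of $H$. For a vertex set $S$, the set $N[S]$ consists of $S$ and all neighbours of its vertices. A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbours. An \emph{embedding} is an injective homomorphism. The letter $f$ denotes computable functions, not always the same one.

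All classes are recursively enumerable, and all reductions are deterministic many-one fpt-reductions. In \textsc{Multicoloured Clique} we are given a graph whose vertices are partitioned into $k$ independent sets, and we ask for a $k$-clique. This problem is \Wone-hard with parameter $k$~\cite{FHRV}.

\subsection{Patterns and hard classes}

\begin{definition}[Hard class]
A class $\cH$ of graphs is \emph{hard} if the following promise problem is \Wone-hard with parameter $|H|$. Given $H\in\cH$ and a graph $G$, distinguish the case that $H$ is isomorphic to an induced subgraph of $G$ from the case that $H$ has no embedding into $G$.
\end{definition}

\noindent
In the terminology of~\cite{DGMR}, a \emph{pattern} colours each pair of its vertices black, red or white. An occurrence in $G$ is an injective map that sends black pairs to edges and red pairs to non-edges. An induced copy of the black graph is an occurrence, and every occurrence is an embedding of the black graph. Complementing the host exchanges black and red. This gives:

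\begin{observation}\label{obs:patterns}
If the black graphs or the red graphs of a class of patterns form a hard class, then detecting these patterns is \Wone-hard.
\end{observation}

\subsection{Fragmentability}

The following notion, also known as hyperfiniteness, is studied for example in~\cite{EF}.

\begin{definition}[Fragmentable]
Let $\fr_c(H)$ be the least number of vertices whose deletion leaves only components with at most $c$ vertices. A class $\cH$ is \emph{fragmentable} if for every $\varepsilon>0$ there is a $c$ such that $\fr_c(H)\leq\varepsilon|H|$ for all $H\in\cH$.
\end{definition}

\noindent
Clearly $\tw(H)\leq\fr_c(H)+c$. We need a standard bound in the other direction.

\begin{observation}\label{obs:fragment}
If $F$ has a tree decomposition with bags of size at most $b$, then $\fr_c(F)\leq b|F|/c$.
\end{observation}
\begin{proof}
Assume $|F|>c$ and root the decomposition. Take a lowest node for which the union $W$ of the bags in its subtree has more than $c$ vertices. After we delete the bag of this node, every component that meets $W$ lies inside $W$ and has at most $c$ vertices. Continue with $F-W$.
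\end{proof}

\subsection{Homomorphisms and cores}

The \emph{core} of a relational structure is a smallest substructure to which it has a homomorphism. The treewidth of a structure is that of the graph which joins two distinct elements if they share a tuple. We use the following result as a black box.

\begin{theorem}[Grohe~\cite{Grohe}]\label{thm:grohe}
Let $\mathcal C$ be a recursively enumerable class of relational structures of bounded arity whose cores have unbounded treewidth. Given $\mathbf A\in\mathcal C$ and a structure $\mathbf B$, it is \Wone-hard, parameterised by the size of $\mathbf A$, to decide whether there is a homomorphism $\mathbf A\to\mathbf B$.
\end{theorem}

\noindent
One well-known consequence lets us assume that our patterns have bounded chromatic number.

\begin{observation}\label{obs:chromatic}
Every class of graphs of unbounded chromatic number is hard.
\end{observation}
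\begin{proof}
A graph and its core have the same chromatic number, so the cores have unbounded treewidth. Given $H$ and $\mathbf B$, let $G$ have vertex set $V(H)\times B$. Join $(v,b)$ to $(v',b')$ if $vv'\in E(H)$ and both $(b,b')$ and $(b',b)$ are tuples of $\mathbf B$. A homomorphism $\beta\colon H\to\mathbf B$ gives the induced copy $v\mapsto(v,\beta(v))$. Conversely, an embedding of $H$ into $G$ projects to a homomorphism $H\to\mathbf B$.
\end{proof}

\section{A general hardness theorem}\label{sec:general}

\begin{theorem}\label{thm:main}
Every recursively enumerable class of graphs that is not fragmentable is hard.
\end{theorem}

\noindent
The proof has two ingredients. The first concerns the following way of describing a graph.

\begin{definition}[Split]
A \emph{$(c,\rho)$-split} of $H$ is a partition of $V(H)$ into possibly empty sets $X,Y,Z$ such that $X$ is independent, every component of $H[Y]$ has at most $c$ vertices, and every vertex of $X$ has at most $\rho$ neighbours in $Y$. We allow $\rho=\infty$. Let $\spl_c(H,\rho)$ be the least size of $Z$ in such a split.
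\end{definition}

\noindent
Unless a class is hard, imposing a large constant degree bound on its splits costs very little.

\begin{theorem}\label{thm:dense}
If $\cH$ is not hard, then there is a constant $C$ such that for all $H\in\cH$ and all integers $c,\rho\geq1$,
\[
\spl_c(H,\rho)\leq\spl_c(H,\infty)+Cc|H|/\rho .
\]
\end{theorem}

\noindent
The second ingredient applies when bounding the degrees of the patterns is cheaper than fragmenting them.

\begin{theorem}\label{thm:sparse}
Let $\alpha\geq\gamma>0$, let $\Delta\geq2$ be an integer, and let $H_1,H_2,\ldots\in\cH$. Suppose that
\begin{enumerate}
\item $\liminf_{i}\fr_c(H_i)/|H_i|\geq\alpha$ for every $c$, and
\item each $H_i$ has a set of at most $(\alpha-\gamma)|H_i|$ vertices whose deletion leaves maximum degree at most $\Delta$.
\end{enumerate}
Then $\cH$ is hard, even on instances $(H,G)$ in which $G$ is $\Delta(H)$-degenerate.
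\end{theorem}

\subsection{The dense part}

We begin with the threshold graph. The point of the next lemma is that the bounds in its second property do not depend on $h$.

\begin{lemma}\label{lem:sketch}
Given $k,h,n$, we can compute in time $f(k,h)\,n^{O(1)}$ sets $T$ and $\Sigma$, and a bipartite graph $\Lambda$ between the \emph{atoms} $[n]\times T$ and the \emph{sketches} $\Sigma$, with the following properties.
\begin{enumerate}
\item For all $v_1,\dots,v_k\in[n]$ there are $t_1,\dots,t_k\in T$ such that the atoms $(v_1,t_1),\dots,(v_k,t_k)$ have at least $h$ common neighbours.
\item Every subgraph with at most $2h$ atoms and at most $h$ sketches has an orientation in which each atom has out-degree at most $k+1$ and each sketch has out-degree at most $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbb K$ be the algebraic closure of $\mathbb F_2$. Let $\mathcal Q$ be the vector space of all tuples $Q=(Q_1,\dots,Q_h)$ of polynomials over $\mathbb K$ in $2k$ variables and of degree at most $2h^2$. Each $Q$ defines an infinite bipartite graph with atoms $\mathbb K^k\times\mathbb K$ and sketches $\mathbb K^k\times[h]$, in which
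\[
(v,t)\text{ is adjacent to }(w,j)\iff Q_j(v,w)=t .
\]
Call $Q$ \emph{good} if any $a\leq2h$ atoms and $b\leq h$ sketches span at most $(k+1)a+kb$ edges.

We show that a good $Q$ exists. Fix a bipartite graph $\Phi$ with sides of sizes $a\leq2h$ and $b\leq h$ and with $m>(k+1)a+kb$ edges. Fix also an index $j\in[h]$ for each vertex of its second side. A placement of the vertices of $\Phi$ on atoms and sketches, with these indices, is a point of $\mathbb K^{(k+1)a+kb}$. Let $W$ be the constructible set of pairs consisting of some $Q$ and a placement that embeds $\Phi$ into the graph of $Q$.

Consider a placement that occurs in $W$. Each edge of $\Phi$ imposes a linear equation $Q_j(v,w)=t$ on $Q$. Different edges have different triples $(v,w,j)$, because the triple determines $t$ and the placement is injective. Polynomials of degree at most $m\leq2h^2$ can take arbitrary values on $m$ distinct points, so these $m$ equations are independent. Therefore
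\[
\dim W\leq(k+1)a+kb+\dim\mathcal Q-m<\dim\mathcal Q ,
\]
and the projection of $W$ to $\mathcal Q$ lies in a proper Zariski-closed subset. There are finitely many choices of $\Phi$ and of the indices, and finitely many proper closed subsets do not cover $\mathcal Q$. Hence some $Q$ is good.

The coefficients of any $Q$ lie in a finite field. Whether $Q$ is good is decidable, since it amounts to the unsolvability over $\mathbb K$ of finitely many systems of polynomial equations and inequations. By enumeration we thus find, in time $f(k,h)$, a good $Q$ over some field $\mathbb F_{q_0}$.

Let $q$ be the least of $q_0,q_0^2,\ldots$ with $q^k\geq n$, so that $q^k\leq q_0^kn$. Construct the extension $\mathbb F_q$ by brute force and identify $[n]$ with a subset of $\mathbb F_q^k$. Put $T=\mathbb F_q$ and $\Sigma=\mathbb F_q^k\times[h]$, and let $\Lambda$ be the graph of $Q$ restricted to $[n]\times T$ and $\Sigma$.

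The map $(w,j)\mapsto(Q_j(v_i,w))_{i\in[k]}$ sends $hq^k$ sketches to $q^k$ possible values, so it takes some value $(t_1,\dots,t_k)$ at least $h$ times. This is the first property. For the second, we must assign each edge to one of its ends, where atoms have capacity $k+1$ and sketches have capacity $k$. Goodness is exactly Hall's condition for such an assignment.
\end{proof}

\noindent
A pattern now encodes the clique problem whenever a slightly smaller degree bound forces a noticeably larger set $Z$.

\begin{lemma}\label{lem:gap}
Let $k\geq3$, $s=\binom k2$ and $\theta=1-\frac1{4s}$. Let $H$ be a graph with $h$ vertices, $c\geq1$ an integer and $\rho>0$ a rational such that
\begin{equation}\label{eq:gap}
\spl_c(H,\theta\rho)>\spl_c(H,\rho)+8cs^4h/\rho .
\end{equation}
Given an $n$-vertex instance $J$ of \textsc{Multicoloured Clique} with $k$ parts, we can construct a graph $G$ in time $f(k,h,c,\rho)\,n^{O(1)}$ with the following property. If $J$ has a $k$-clique, then $G$ contains an induced copy of $H$. Otherwise $H$ has no embedding into $G$.
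\end{lemma}
\begin{proof}
Call the $s$ two-element subsets of $[k]$ \emph{types}. Take an optimal $(c,\rho)$-split $(X,Y,Z)$. Give each component of $H[Y]$ an independent uniformly random type, which its vertices inherit. For $x\in X$, the number of neighbours in $Y$ of a given type has mean at most $\rho/s$ and variance at most $c\rho/s$. By Chebyshev's inequality and a union bound, the probability that $x$ has more than
\[
\mu\coloneqq\frac\rho s+\frac\rho{2s^2}
\]
neighbours of some type is at most $4cs^4/\rho$. By exhaustive search we find an assignment of types with at most $4cs^4h/\rho$ such vertices, and we move these vertices from $X$ to $Z$. Now every $x\in X$ has at most $\mu$ neighbours of each type, and
\begin{equation}\label{eq:Z}
|Z|\leq\spl_c(H,\rho)+4cs^4h/\rho .
\end{equation}
Note that $X\neq\varnothing$, as otherwise we would have a $(c,\theta\rho)$-split contradicting~\eqref{eq:gap}.

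\smallskip\noindent
\textbf{Construction.}
Let $V(J)=[n]$ and apply \Cref{lem:sketch}. Let $J^*$ be the graph on the atoms in which $(v,t)$ and $(v',t')$ are adjacent if $vv'\in E(J)$. The type of this edge is the pair of parts containing $v$ and $v'$. A $k$-clique of $J^*$ projects to a $k$-clique of $J$.

Compute a perfect hash family, that is, a family of maps $\kappa\colon\Sigma\to X$ such that every $|X|$-element subset of $\Sigma$ is mapped bijectively by some member. This takes time $2^{O(h)}|\Sigma|^{O(1)}$~\cite{NSS}.

Every vertex of $G$ will have a \emph{role} in $V(H)$. The graph $G$ contains each $z\in Z$ once, with role $z$. In addition it has a separate \emph{layer} for each $\kappa$, which consists of
\begin{itemize}
\item a vertex $\sigma$ with role $\kappa(\sigma)$ for each sketch $\sigma$, and
\item a vertex $(y,e)$ with role $y$ for each $y\in Y$ and each edge $e$ of $J^*$ of the same type as $y$.
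\end{itemize}
Two vertices of $G$ are adjacent if their roles are adjacent in $H$ and one of the following holds:
\begin{itemize}
\item one of them belongs to $Z$;
\item they are $(y,e)$ and $(y',e)$, in the same layer and with the same $e$;
\item they are $\sigma$ and $(y,e)$, in the same layer, and $\sigma$ is adjacent in $\Lambda$ to both ends of $e$.
\end{itemize}

\smallskip\noindent
\textbf{Case 1.} $J$ has a clique $v_1,\dots,v_k$, with $v_i$ in the $i$th part.

\noindent
Choose atoms $a_i=(v_i,t_i)$ with a set $\Sigma_0$ of $|X|$ common neighbours, and choose $\kappa$ bijective on $\Sigma_0$. Take $Z$ and, from the layer of $\kappa$, the set $\Sigma_0$ and the vertex $(y,a_ia_j)$ for each $y\in Y$, where $\{i,j\}$ is the type of $y$. We have taken one vertex of each role, and two of them are adjacent exactly if their roles are. So they induce a copy of $H$.

\smallskip\noindent
\textbf{Case 2.} $J$ has no $k$-clique.

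\noindent
Suppose that $\phi$ embeds $H$ into $G$. Let $X'$, $Y'$ and $Z'$ be the preimages of the sketches, of the vertices $(y,e)$, and of $Z$. Then $(X',Y',Z')$ is a $(c,\infty)$-split with $|Z'|\leq|Z|$. We show that most vertices of $X'$ have at most $\theta\rho$ neighbours in $Y'$.

In each layer, the image of $\phi$ involves at most $h$ sketches and, as ends of the edges $e$, at most $2h$ atoms. Orient the subgraph of $\Lambda$ that they induce as in \Cref{lem:sketch}. An edge of $H$ between $X'$ and $Y'$ is mapped to an edge between some $\sigma$ and some $(y,e)$ in one layer. Call it \emph{ordinary} if both ends of $e$ are out-neighbours of $\sigma$.

The at most $k$ out-neighbours of a sketch span at most $s-1$ edges of $J^*$, since $J^*$ has no $k$-clique. For each such edge $e$, the sketch has at most $\mu$ neighbours $(y,e)$. So the number of ordinary edges at a vertex of $X'$ is at most
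\[
(s-1)\mu\leq\rho-\frac\rho{2s}.
\]
If an edge is not ordinary, then $\sigma$ is an out-neighbour of an end of $e$. Each vertex of $Y'$ therefore meets at most $2(k+1)$ such edges, and there are at most $2(k+1)h$ of them in total. The number of vertices of $X'$ that meet more than $\rho/(4s)$ of them is thus at most $8s(k+1)h/\rho\leq4cs^4h/\rho$. Moving these vertices to $Z'$ leaves a $(c,\theta\rho)$-split. By~\eqref{eq:Z}, this split contradicts~\eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of \Cref{thm:dense}]
Suppose that for every $k\geq3$ some $H\in\cH$, $c$ and $\rho$ satisfy~\eqref{eq:gap}. We can find them by enumeration, in time depending only on $k$, and \Cref{lem:gap} shows that $\cH$ is hard.

So there is a $k$ for which~\eqref{eq:gap} always fails. Use this for the values $\rho_j=\rho\theta^{-j}$ with $j\geq1$. Since $\spl_c(H,\rho_j)=\spl_c(H,\infty)$ once $\rho_j\geq|H|$, adding up the inequalities gives
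\[
\spl_c(H,\rho)-\spl_c(H,\infty)\leq\frac{8cs^4|H|}{\rho}\sum_{j\geq1}\theta^j\leq\frac{32s^5c|H|}{\rho}.\qedhere
\]
\end{proof}

\subsection{The sparse part}

Throughout this subsection we assume the hypotheses of \Cref{thm:sparse} and fix
\[
\lambda=\lceil4/\gamma\rceil,\qquad L=2\lambda,\qquad M=\Delta^{L+1},\qquad\zeta=\gamma/4 .
\]

\begin{definition}[Scheme]
A \emph{$c$-scheme} of $H$ is a triple $\cS=(A,P,U)$ of disjoint vertex sets, whose elements we call \emph{apices}, \emph{pins} and \emph{hubs}, with the following properties. The components of $H-(A\cup P\cup U)$ are called \emph{gadgets}.
\begin{description}
\item[(S1)] Every gadget has at most $c$ vertices.
\item[(S2)] Distinct hubs have distance more than $L$ in $H-(A\cup P)$.
\item[(S3)] In $H-A$, every vertex has at most $M$ pins within distance $L$.
\end{description}
The \emph{cost} of $\cS$ is $\lambda|A|+|P|$. The least cost of a $c$-scheme is $\opt_c(H)$, and schemes that attain it are \emph{optimal}.
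\end{definition}

\noindent
In the reduction, hubs act as variables and gadgets as constraints, while apices and pins appear in the host only once. Pins serve as landmarks that tell nearby hubs apart. This is recorded by the following structure.

\begin{definition}[Hub structure]
The \emph{hub structure} $\mathbf U(\cS)$ has universe $U$. It has a binary relation $E$, which contains $(u,u')$ if $u$ and $u'$ are distinct hubs adjacent to a common gadget. For each pin $p$ it has a unary relation $R_p$, which contains the hubs within distance $L$ of $p$ in $H-A$.
\end{definition}

\noindent
The next notion describes how an unintended copy of $H$ relates to the intended one.

\begin{definition}[Folding]
Let $\cS'=(A',P',U')$ and $\cS=(A,P,U)$ be $c$-schemes of $H$. A \emph{folding} $\cS'\to\cS$ is a homomorphism $\psi\colon H\to H$ with $\psi^{-1}(A)=A'$, $\psi^{-1}(P)=P'$ and $\psi^{-1}(U)=U'$ that is injective on $A'\cup P'$ and on $N[g]$ for every gadget $g$ of $\cS'$.
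\end{definition}

\noindent
A folding maps each gadget into a gadget, so a composition of foldings is a folding. Foldings therefore define a preorder on the finitely many optimal $c$-schemes of $H$. We call an optimal scheme $\cS$ \emph{minimal} if it is minimal in this preorder. That is, whenever an optimal $\cS'$ has a folding to $\cS$, there is also a folding $\cS\to\cS'$. Minimal schemes exist and can be computed by brute force.

\begin{lemma}\label{lem:product}
Let $\cS$ be a minimal $c$-scheme of $H$ and let $\mathbf B$ be a structure over the vocabulary of $\mathbf U(\cS)$. For fixed $c$, we can construct in polynomial time a $\Delta(H)$-degenerate graph $G$ with the following properties. If there is a homomorphism $\mathbf U(\cS)\to\mathbf B$, then $G$ contains an induced copy of $H$. Otherwise $H$ has no embedding into $G$.
\end{lemma}
\begin{proof}
Let $D(v)=\varnothing$ for $v\in A\cup P$, let $D(v)=\{v\}$ for $v\in U$, and let $D(v)=N[g]\cap U$ for $v$ in a gadget $g$. By (S2), each vertex of a gadget is adjacent to at most one hub, so $|D(v)|\leq c$.

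The vertices of $G$ are the pairs $(v,\beta)$, where $v\in V(H)$ and $\beta$ is a homomorphism to $\mathbf B$ from the substructure of $\mathbf U(\cS)$ induced by $D(v)$. Join $(v,\beta)$ to $(v',\beta')$ if $vv'\in E(H)$ and the maps $\beta$ and $\beta'$ agree on $D(v)\cap D(v')$. Let $\pi\colon G\to H$ be the projection to the first coordinate.

Order $G$ so that the apices and pins come first, then the copies of hubs, then the copies of gadget vertices. If $(v',\beta')$ is an earlier neighbour of $(v,\beta)$, then $D(v')\subseteq D(v)$, so $\beta'$ is determined by $v'$ and $\beta$. Hence $G$ is $\Delta(H)$-degenerate. A homomorphism $\beta\colon\mathbf U(\cS)\to\mathbf B$ gives the induced copy $v\mapsto(v,\beta|_{D(v)})$ of $H$.

For the converse, let $\phi$ embed $H$ into $G$. Put $\psi_0=\pi\phi$, and let $\cS'=(A',P',U')$ consist of the preimages of $A$, $P$ and $U$ under $\psi_0$.

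\begin{claim}
$\cS'$ is an optimal $c$-scheme and $\psi_0$ is a folding $\cS'\to\cS$.
\end{claim}
\begin{proof}
Apices and pins have one copy each in $G$, so $\psi_0$ is injective on $A'\cup P'$. In particular, $\cS'$ costs no more than $\cS$.

A gadget $g'$ of $\cS'$ is connected, so $\phi(g')\subseteq g\times\{\beta\}$ for a single gadget $g$ of $\cS$ and a single $\beta$. Every vertex in $\phi(N[g'])$ then has the form $(v,\beta|_{D(v)})$, and $\pi$ is injective on such vertices. So $\psi_0$ is injective on $N[g']$, and (S1) follows.

For (S2), take a shortest path in $H-(A'\cup P')$ that joins two distinct vertices of $U'$. It is a single edge, or its interior lies in one gadget. In both cases $\psi_0$ maps it injectively to a path in $H-(A\cup P)$ between two hubs, so it is longer than $L$. Property (S3) holds because $\psi_0$ is a homomorphism from $H-A'$ to $H-A$ that maps $P'$ injectively into $P$.
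\end{proof}

\noindent
By minimality there is a folding $\psi_1\colon\cS\to\cS'$. Then $\psi=\psi_0\psi_1$ is a folding $\cS\to\cS$. It permutes $P$, so $\psi^j$ fixes every pin for some $j\geq1$. The homomorphism $\tau=\phi\psi_1\psi^{j-1}$ from $H$ to $G$ satisfies $\pi\tau=\psi^j$. For a hub $u$, the vertex $\tau(u)$ is a copy of the hub $\psi^j(u)$, and it assigns to that hub some element $b_u$ of $\mathbf B$. We check that $u\mapsto b_u$ is a homomorphism $\mathbf U(\cS)\to\mathbf B$.

Let $u\in R_p$. Since $\psi^j$ maps $H-A$ to itself and fixes $p$, we have $\psi^j(u)\in R_p$, and hence $b_u\in R_p^{\mathbf B}$. Next, let $u\neq u'$ be hubs adjacent to a gadget $g$. Then $\tau(g)\subseteq g^*\times\{\beta\}$ for a single gadget $g^*$ and a single $\beta$. The hubs $\psi^j(u)$ and $\psi^j(u')$ are both adjacent to $g^*$, and they are distinct because $\psi^j$ is a folding. Hence
\[
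(b_u,b_{u'})=\big(\beta(\psi^j(u)),\,\beta(\psi^j(u'))\big)\in E^{\mathbf B}.\qedhere
\]
\end{proof}

\noindent
It remains to find one value of $c$ for which the cores of the hub structures have unbounded treewidth. First we show that optimal schemes have many pins.

\begin{lemma}\label{lem:pins}
For every $c$ and all sufficiently large $i$, every optimal $c$-scheme of $H_i$ has at least $\zeta|H_i|$ pins.
\end{lemma}
\begin{proof}
Write $H=H_i$ and $h=|H|$. Take the set from the second hypothesis of \Cref{thm:sparse} as apices and all other vertices as pins. By the choice of $M$ this is a $c$-scheme, and it costs at most $\lambda(\alpha-\gamma)h+h$. An optimal scheme $(A,P,U)$ therefore has $|A|\leq(\alpha-\gamma+1/\lambda)h$.

Consider the hubs that lie in components of $H-(A\cup P)$ with more than $\lambda$ vertices. In that graph, the balls of radius $\lambda$ around them have more than $\lambda$ vertices each, and they are disjoint by (S2). So there are at most $h/\lambda$ such hubs. Deleting them together with $A\cup P$ shows that
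\[
\fr_{\max\{c,\lambda\}}(H)\leq|A|+|P|+h/\lambda\leq(\alpha-\gamma/2)h+|P| .
\]
For large $i$ the left-hand side is at least $(\alpha-\gamma/4)h$, and the lemma follows.
\end{proof}

\noindent
If the core has small treewidth, then larger gadgets let us turn many pins into hubs. It is essential that the resulting saving depends neither on $c$ nor on the treewidth.

\begin{lemma}\label{lem:improve}
For all $c$ and $w$ there is a $c'$ with the following property. Let $\cS$ be a $c$-scheme of a graph $H$ with at least $\zeta|H|$ pins. Suppose that $\mathbf U(\cS)$ is empty or has a core of treewidth at most $w$. Then $H$ has a $c'$-scheme whose cost is lower than that of $\cS$ by at least $\frac{\zeta}{4M}|H|$.
\end{lemma}
\begin{proof}
Let $\cS=(A,P,U)$ and $h=|H|$. By (S3), each hub lies in at most $M$ of the sets $R_p$, so $\sum_p|R_p|\leq Mh$. Hence at least $\zeta h/2$ pins satisfy $|R_p|\leq2M/\zeta$. Using (S3) again, we greedily select from these pins a set $I$ whose members have pairwise distance more than $L$ in $H-A$, with
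\[
|I|\geq\frac{\zeta h}{2M}.
\]
Let $U_0=\bigcup_{p\in I}R_p$, and let $F$ be the subgraph of $H$ induced by $U_0$ and all gadgets.

We bound the treewidth of $F$. Let $r$ be a homomorphism from $\mathbf U(\cS)$ to its core. If $u\in R_p$, then $r(u)\in R_p$. Each element of the core lies in at most $M$ sets $R_p$, and so it has at most $2M^2/\zeta$ preimages in $U_0$. Take a tree decomposition of the core of width at most $w$ and replace each element by these preimages. We obtain a tree decomposition of the graph that $E$ induces on $U_0$. For each gadget $g$, the set $N[g]\cap U_0$ is a clique of this graph, so it lies in some bag. Attach to that bag a new bag $g\cup(N[g]\cap U_0)$. The result is a tree decomposition of $F$ whose bags have size at most
\[
b\coloneqq\max\{2c,\;2(w+1)M^2/\zeta\}.
\]
Put $c'=\lceil4M\lambda b/\zeta\rceil$. By \Cref{obs:fragment}, there is a set $S\subseteq V(F)$ with $\lambda|S|\leq\zeta h/(4M)$ such that all components of $F-S$ have at most $c'$ vertices. We claim that
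\[
\big(A\cup S,\;\;P\setminus I,\;\;(U\setminus U_0)\cup I\big)
\]
is a $c'$-scheme. Its cost is lower than that of $\cS$ by $|I|-\lambda|S|\geq\zeta h/(4M)$, as required.

The gadgets are the components of $F-S$, which gives (S1). Property (S3) is inherited, since we only added apices and removed pins. If (S2) fails, take a shortest violating path. It avoids $A\cup(P\setminus I)$ and has no vertex of $I$ in its interior. If neither end is in $I$, then the path violates (S2) for $\cS$. If one end is $p\in I$, then the other end is not in $I$, by the choice of $I$. It is not in $U\setminus U_0$ either, because $R_p\subseteq U_0$. So no such path exists.
\end{proof}

\begin{proof}[Proof of \Cref{thm:sparse}]
Let $\omega_c=\liminf_i\opt_c(H_i)/|H_i|$, and fix $c$ such that
\[
\omega_c<\inf_{c'}\omega_{c'}+\frac\zeta{4M}.
\]
Let $\mathcal C$ be the class of non-empty hub structures of minimal $c$-schemes of graphs in $\cH$. This class is recursively enumerable and has arity at most two. Suppose that its cores have treewidth at most $w$. Then \Cref{lem:pins,lem:improve} give a single $c'$ such that $\opt_{c'}(H_i)\leq\opt_c(H_i)-\frac\zeta{4M}|H_i|$ for all large $i$. So $\omega_{c'}\leq\omega_c-\frac\zeta{4M}$, against the choice of $c$.

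Thus \Cref{thm:grohe} applies to $\mathcal C$. Given $\mathbf A\in\mathcal C$ and $\mathbf B$, we enumerate $\cH$ until we find a graph $H$ and a minimal $c$-scheme with hub structure $\mathbf A$. The time for this depends only on $\mathbf A$. We then apply \Cref{lem:product}. As $c$ is a constant, this is an fpt-reduction.
\end{proof}

\subsection{Combining the two parts}

\begin{proof}[Proof of \Cref{thm:main}]
Suppose that $\cH$ is neither fragmentable nor hard. By \Cref{obs:chromatic}, all its members are $\chi$-colourable for some constant $\chi$.

There are $\varepsilon>0$ and $H_1,H_2,\ldots\in\cH$ with $\fr_i(H_i)>\varepsilon|H_i|$. By a diagonal argument we pass to a subsequence along which
\[
\alpha_c\coloneqq\lim_i\fr_c(H_i)/|H_i|
\]
exists for every $c$. The numbers $\alpha_c$ are non-increasing and at least $\varepsilon$. Let $\alpha$ be their limit, put $\gamma=\alpha/(4\chi)$, and fix $c$ with $\alpha_c<\alpha+\gamma$.

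Let $i$ be large, and write $H=H_i$ and $h=|H|$. Choose a set $W$ of at most $(\alpha+\gamma)h$ vertices such that all components of $H-W$ have at most $c$ vertices. It contains an independent set $X$ with $|X|\geq|W|/\chi$. Then $(X,\,V(H)\setminus W,\,W\setminus X)$ is a $(c,\infty)$-split, so
\[
\spl_c(H,\infty)\leq(1-1/\chi)(\alpha+\gamma)h\leq(\alpha-3\gamma)h .
\]
Let $C$ be the constant of \Cref{thm:dense} and let $\rho\geq Cc/\gamma$ be a positive integer. Then $H$ has a $(c,\rho)$-split whose third set $Z$ has at most $(\alpha-2\gamma)h$ vertices. The graph $H-Z$ has at most $(\rho+c)h$ edges, so at most $\gamma h$ of its vertices have degree above $\Delta\coloneqq\lceil2(\rho+c)/\gamma\rceil$. Deleting these as well, we reach maximum degree at most $\Delta$ with at most $(\alpha-\gamma)h$ deletions.

The number $\Delta$ does not depend on $i$. After discarding finitely many graphs $H_i$, both hypotheses of \Cref{thm:sparse} hold. So $\cH$ is hard, a contradiction.
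\end{proof}

\section{Concrete applications}\label{sec:applications}

\subsection{Dense patterns and expanders}

\begin{corollary}\label{cor:linear}
Let $\delta>0$. A class is hard if it contains arbitrarily large graphs $H$ with $\tw(H)\geq\delta|H|$. In particular, this holds if it contains arbitrarily large graphs with $\|H\|\geq\delta|H|^2$, or arbitrarily large graphs of vertex expansion at least $\delta$.
\end{corollary}
\begin{proof}
In a fragmentable class we would have $\tw(H)\leq\frac\delta2|H|+c$ for a constant $c$, so \Cref{thm:main} applies. Dense graphs have linear treewidth because $\|H\|\leq\tw(H)\,|H|$. Expanders have linear treewidth because all their balanced separators have linear size.
\end{proof}

\noindent
\Cref{thm:main} also covers classes whose treewidth grows arbitrarily slowly compared with $|H|$.

\begin{corollary}
Let $\delta,K>0$. A class is hard if it contains either
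\begin{enumerate}
\item graphs of arbitrarily large average degree $\bar d$ with maximum degree at most $K\bar d$, or
\item graphs of arbitrarily large girth with average degree at least $2+\delta$ and maximum degree at most $K$.
\end{enumerate}
\end{corollary}
\begin{proof}
In the first case, deleting at most $|H|/(4K)$ vertices leaves at least $\bar d|H|/4$ edges, and hence a component with more than $\bar d/2$ vertices. In the second, deleting at most $\delta|H|/(4K)$ vertices leaves more than $|H|$ edges, and hence a cycle, which is long. So neither class is fragmentable.
\end{proof}

\subsection{Bipartite patterns}

For bipartite graphs, \Cref{thm:dense} alone gives a quantitative criterion, which applies to some fragmentable classes as well.

\begin{corollary}\label{cor:bipartite}
A class of bipartite graphs is hard unless its members $H$ have degeneracy $O(\sqrt{|H|})$.
\end{corollary}
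\begin{proof}
A bipartite graph has $\spl_1(H,\infty)=0$. If the class is not hard, then \Cref{thm:dense} with $\rho=\lceil\sqrt{|H|}\rceil$ gives a $(1,\rho)$-split $(X,Y,Z)$ with $|Z|\leq C\sqrt{|H|}$. In the order $Z,Y,X$, every vertex has at most $|Z|+\rho$ earlier neighbours.
\end{proof}

\noindent
A pattern is \emph{bipartite} in the sense of~\cite{DGMR} if its vertices split into two sides such that all pairs within a side are white.

\begin{corollary}
Detecting the members $H$ of a class of bipartite patterns is \Wone-hard unless they have $O(|H|^{3/2})$ non-white pairs.
\end{corollary}
\begin{proof}
A $d$-degenerate graph on $h$ vertices has at most $dh$ edges. Apply \Cref{cor:bipartite} to the black graphs and to the red graphs, and use \Cref{obs:patterns}.
\end{proof}

\noindent
Balanced bicliques, co-matchings, ladders and semi-ladders are thus all hard for one common reason, and they stay hard under any recolouring that leaves a constant fraction of the pairs between the sides non-white. For the individual problems, see Lin~\cite{Lin} on bicliques and Manurangsi~\cite{Man} on the ladder and semi-ladder index.

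\subsection{Degenerate hosts}

Bicliques and co-matchings become easy when the host is degenerate~\cite{DGMR}. Sparse non-fragmentable patterns never do.

\begin{corollary}
Let $\cH$ be a non-fragmentable class of bounded average degree. Then $\cH$ is hard even if the parameter is $|H|$ plus the degeneracy of the host. If $\cH$ has maximum degree $\Delta$, then it is hard on $\Delta$-degenerate hosts.
\end{corollary}
\begin{proof}
Choose $\alpha>0$ and $H_i\in\cH$ with $\fr_i(H_i)>\alpha|H_i|$. If the average degree is at most $\bar d$, then at most $\alpha|H_i|/2$ vertices have degree above $2\bar d/\alpha$. Apply \Cref{thm:sparse} with $\gamma=\alpha/2$.
\end{proof}

\noindent
Exact counting of these patterns in degenerate hosts was known to be hard~\cite{BR}. The corollary shows that it is already hard to tell whether the count is zero, and therefore to approximate it within any factor.

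\section{Conclusion}

We proved Grohe's embedding conjecture for all classes of patterns that are not fragmentable. Consequently, for every class $\cH$, either finding a copy of $H\in\cH$ is \Wone-hard, or the treewidth is sublinear and colour coding~\cite{AYZ} finds a copy in time $f(|H|)\,n^{o(|H|)}$.

Our arguments do not decide the conjecture for fragmentable classes, and they do not recover the hardness of grids and walls~\cite{CGL}. \Cref{lem:improve} obtains its saving by enlarging the gadgets. In a fragmentable class larger gadgets drive the relative cost to zero anyway, so no contradiction results. It would be interesting to know whether a different cost reaches all patterns of treewidth $|H|^{\delta}$, and whether the square root in \Cref{cor:bipartite} can be replaced by a constant.

\end{document}
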